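\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{defn}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\La}{\Lambda}
\newcommand{\del}{\partial}

\begin{document}
\title{Lagrangian concordance of Legendrian knots is nowhere antisymmetric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every Legendrian knot in a closed contact $3$--manifold is Lagrangian concordant, in both directions, to infinitely many hyperbolic Legendrian knots. For the standard unknot this answers a question of Cornwell, Ng and Sivek. In the standard $3$--sphere, every Legendrian knot is also concordant in both directions to arbitrarily many knots which are smoothly isotopic but not Legendrian isotopic to one another. As an application, infinitely many hyperbolic homology spheres embed in $\R^4$ as hypersurfaces of contact type.
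\end{abstract}
\maketitle

\section{Introduction}

Let $Y$ be a connected $3$--manifold with a cooriented contact structure $\xi=\ker\alpha$. A knot in $Y$ is \emph{Legendrian} if it is everywhere tangent to $\xi$. Equivalently, the cylinder over it is Lagrangian in the symplectisation $(\R\times Y,d(e^v\alpha))$. Chantraine \cite{Cha1} introduced the following relation.

\begin{defn}
A \emph{Lagrangian concordance} from $\La_-$ to $\La_+$ is an embedded Lagrangian cylinder in $\R\times Y$ which, outside a compact set, is $((-\infty,-T]\times\La_-)\cup([T,\infty)\times\La_+)$. If one exists we write $\La_-\prec\La_+$.
\end{defn}

The first theorem of \cite{Cha1} says that Legendrian isotopic knots are concordant in both directions. So $\prec$ is a preorder on Legendrian isotopy classes. The converse, that is, the antisymmetry of $\prec$, was left open there and was asked again in \cite{CNS,CDGG}.

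Dimitroglou Rizell and Golovko showed that antisymmetry fails for certain knots in the standard $S^3$. Their first examples \cite{DRG1} are stabilised many times. Their later ones \cite{DRG2} are satellites of such knots and have Lagrangian fillings of positive genus; the case of genus zero is left open in \cite[Remark 1.4]{DRG2}. In all these examples the two knots are told apart by their smooth types.

The most studied case is that of the unknot $U$ with $tb=-1$. Cornwell, Ng and Sivek \cite{CNS} asked whether a nontrivial knot $\La$ can satisfy $U\prec\La\prec U$. Obstructions are given in \cite{Cha2,CNS,CL,Wu}.

Our first result says that antisymmetry fails at every Legendrian knot.

\begin{Thm}\label{A}
Let $Y$ be closed, or the interior of a compact manifold bounded by tori. For every Legendrian knot $\La\subset(Y,\xi)$ there are Legendrian knots $\La_1,\La_2,\dots$ such that
$$\La\prec\La_n\prec\La\qquad\text{for all }n,$$
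and whose complements are hyperbolic and pairwise non-homeomorphic.
\end{Thm}

\begin{Cor}
Infinitely many hyperbolic knot types in $S^3$ have a Legendrian representative $\La$ with $U\prec\La\prec U$.
\end{Cor}

Theorem \ref{A} is proved in Section \ref{bands}. As in \cite{DRG1,DRG2}, the source of flexibility is the approximation theorem of Dimitroglou Rizell \cite{DR2}, which requires many stabilisations. We apply it to the core of a band joining $\La$ to a small unknot. The trivial band gives back $\La$ however often its core is stabilised, so the stabilisations cost nothing. That $U$ arises from a stabilised band was already used in \cite{DRG1}, to study front spinning.

One might still hope for antisymmetry within a fixed smooth knot type. This holds for Legendrian simple types \cite[Section 5.2]{Cha1}, and its analogue in high dimensions is false \cite{Gol1}. The next theorem shows that it fails in every equivalence class of the preorder.

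\begin{Thm}\label{B}
For every Legendrian knot $\La$ in the standard $S^3$ and every $N\geq1$ there are Legendrian knots $\La_1,\dots,\La_N$ which are smoothly isotopic to one another, are pairwise not Legendrian isotopic, and satisfy $\La\prec\La_i\prec\La$ for all $i$.
\end{Thm}

Here $N$ cannot be infinite. Concordant knots have the same $tb$ \cite{Cha1}, and a knot type has only finitely many Legendrian representatives with given $tb$ \cite{CGH}. We prove Theorem \ref{B} in Section \ref{fixed}.

Mark and Tosun \cite[Question 1.5]{MT} asked whether any rational homology sphere other than $S^3$ is a hypersurface of contact type in $\R^4$. In Section \ref{app} we deduce the answer from Theorem \ref{A}.

\begin{Thm}\label{C}
Infinitely many hyperbolic integral homology spheres embed in the standard symplectic $\R^4$ as hypersurfaces of contact type, each bounding a contractible Weinstein domain.
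\end{Thm}

That section ends with some remarks and open questions.

\section{Preliminaries}

We use the following conventions.
\begin{itemize}
\item $S^3$ carries its standard contact structure. A generic concordance misses $\R\times\{pt\}$, so our results on $S^3$ also hold in $\R^3$.
\item $J^1\R$ and $J^1S^1$ carry the contact form $dz-y\,dx$.
\item $tb$ and $r$ are the Thurston--Bennequin and rotation numbers, and $TB$ is the maximum of $tb$ over a knot type in $S^3$.
\item \emph{Hyperbolic} means complete hyperbolic of finite volume.
\item A \emph{core} of a solid torus is a knot isotopic in it to the central circle. Nested solid tori are \emph{concentric} if they have a common core.
\item On the boundary of a solid torus in $S^3$, the class $a\mu+b\lambda$ has slope $a/b$, where $\mu$ is the meridian and $\lambda$ the Seifert longitude.
\end{itemize}

\subsection{Concordances in the symplectisation}

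We use freely that $\prec$ is transitive, is invariant under Legendrian isotopy, and is preserved when both knots are stabilised with the same sign \cite{Cha1}. A coorientation preserving contact embedding lifts to a symplectic embedding of symplectisations which commutes with translation. It therefore takes concordances to concordances.

Fix a compatible cylindrical almost complex structure $J$ on $\R\times Y$, so that $J\del_v$ is the Reeb field. A surface is \emph{totally real} if none of its tangent planes is a complex line. Lagrangian surfaces are totally real. The following theorem holds in any contact $3$--manifold.

\begin{Thm}[Dimitroglou Rizell {\cite[Theorem 1.1]{DR2}}]\label{approx}
Let $\Sigma\subset\R\times Y$ be a totally real concordance with cylindrical ends over Legendrian knots $K_\pm$. An arbitrarily $C^0$--small smooth isotopy takes $\Sigma$ to a Lagrangian concordance whose ends are stabilisations of $K_\pm$, obtained from $K_\pm$ by $C^0$--small smooth isotopies of $Y$.

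Suppose that $\Sigma$ contains $\R\times A$ for a closed Legendrian arc $A$, and that $B\subset Y$ is open with $\Sigma\cap(\R\times B)\subset\R\times\operatorname{int}A$. Then the isotopies can be taken to be stationary over $B$.
\end{Thm}

\subsection{Legendrian band sums}\label{sums}

Let $\La\subset Y$ be a Legendrian knot. Fix a Darboux chart $(-3,3)^3\subset J^1\R$ disjoint from $\La$. Let $O\subset[0,1]\times[-1,1]^2$ be a standard unknot, whose front consists of two graphs over $[0,1]$ meeting in cusps at the points $x=0$ and $x=1$ of the $x$--axis.

A \emph{surgery arc} is an embedded Legendrian arc $\eta$ from $\La$ to $O$ which meets $\La\cup O$ only at its endpoints, and is not tangent to it there. A neighbourhood of $\eta$ is contactomorphic to a neighbourhood of a segment of the $x$--axis in $J^1\R$. In this model $\La\cup O$ appears as two cusps which face each other at the ends of the segment. Replacing the cusps by two disjoint strands along the segment gives a Legendrian knot $\La(\eta)$, the ambient surgery of \cite{DR1}.

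The knot $\La(\eta)$ can be placed in any neighbourhood of $\La\cup\eta\cup O$, and its Legendrian isotopy class depends only on $\eta$. Smoothly it is a band sum along a band with core $\eta$ which follows the contact framing. Stabilising $\eta$ a total of $n$ times thus adds $n$ full twists to the band.

There is a Lagrangian saddle cobordism from $\La\cup O$ to $\La(\eta)$, and $O$ bounds a Lagrangian disc over the chart \cite{DR1,EHK}. Together they give
\begin{equation}\label{up}
\La\prec\La(\eta)\qquad\text{for every surgery arc }\eta.
\end{equation}

Call $\eta$ \emph{retractable} if, for some $\delta\in(0,1)$, it meets the box $Q_\delta=[-\delta,2]\times[-2,2]^2$ exactly in the segment $[-\delta,0]$ of the $x$--axis. There is no condition on $\eta$ outside the box.

\begin{Lem}\label{finger}
If $\eta$ is retractable, then $\La(\eta)$ is Legendrian isotopic to $\La$.
\end{Lem}

\begin{proof}
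Near $O$, perform the band sum in the coordinates of the chart. The front of $\La(\eta)\cap Q_\delta$ then consists of two graphs which meet only in a cusp at $x=1$. By a Legendrian isotopy supported in $Q_\delta$, flatten these graphs and move the cusp to $x=-\delta/2$. The resulting knot differs from $\La$ only in the model neighbourhood of $\eta$. There its front is obtained by pulling the cusp of $\La$ along the $x$--axis, which is a Legendrian isotopy.
\end{proof}

\subsection{Legendrian knots and solid tori in $S^3$}

A \emph{standard neighbourhood} $N(K)$ of a Legendrian knot $K$ is a solid torus with core $K$ whose boundary is convex, with two dividing curves of slope $tb(K)$. We need four known facts. The first two come from the classification of tight solid tori; see \cite[Section 4]{Hon} and \cite[Section 3]{EH1}.

\begin{enumerate}
\item[(F1)] Every $N(K)$ is contactomorphic to a standard neighbourhood of $U$, by a map taking $K$ to $U$. We call this map \emph{unknotting} $N(K)$. It adds $-1-tb(K)$ to the slope of every longitude.
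\item[(F2)] Let $V$ be an unknotted solid torus with convex boundary of dividing slope $s$. Then $-\infty<s<0$. For each integer $n<s$, the torus $V$ contains a concentric $N(L)$ with $tb(L)=n$. For each integer $n$ with $s<n<0$, it is contained in a concentric $N(L)$ with $tb(L)=n$.
\item[(F3)] Let $p>q>1$ be coprime. The negative torus knot $T_{-p,q}$ has $TB=-pq$, and the rotation numbers of its representatives with $tb=-pq$ are exactly
$$\pm(p-q-2qk),\qquad k\in\mathbb Z,\quad 0\leq k<(p-q)/q$$
\cite[Section 4]{EH1}. This knot type is uniformly thick: every solid torus with core of type $T_{-p,q}$ lies in the interior of a concentric $N(K)$ with $tb(K)=-pq$ \cite[Theorem 1.2]{EH2}.
\item[(F4)] If $k$ is a knot type with mirror image $\bar k$ and arc index $a(k)$, then $TB(k)+TB(\bar k)=-a(k)$ \cite{DP}. Only finitely many knot types have a given arc index.
\end{enumerate}

\subsection{Hyperbolic exteriors}

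A compact orientable $3$--manifold with nonempty boundary, other than the ball, is \emph{excellent} if it is irreducible, its boundary is incompressible, and every properly embedded incompressible annulus or torus in it is boundary parallel.

\begin{Thm}[Myers {\cite[Theorem 1.1]{Mye}}]\label{myers}
Let $M$ be a compact connected orientable $3$--manifold with no spheres in its boundary. Every properly embedded arc in $M$ is concordant, relative to its endpoints, to an arc with excellent exterior.
\end{Thm}

We also use two theorems of Thurston \cite{Thu}. First, a compact orientable manifold bounded by at least one torus and by no other surface has hyperbolic interior if it is irreducible, atoroidal and not Seifert fibred. Second, all but finitely many Dehn fillings of a given cusp of a hyperbolic manifold are hyperbolic. Their volumes converge strictly from below to that of the unfilled manifold, so each homeomorphism type arises from only finitely many slopes.

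\section{Lagrangian concordance of band sums}\label{bands}

\subsection{Concordances of arcs}

We keep the notation of Section \ref{sums}.

\begin{defn}
Let $\eta_\pm$ be surgery arcs which agree near $\La\cup O$. A \emph{concordance of arcs} from $\eta_-$ to $\eta_+$ is an embedded strip $\Sigma\cong\R\times[0,1]$ in $\R\times Y$ whose two ends are the negative half-cylinder over $\eta_-$ and the positive half-cylinder over $\eta_+$, and such that
$$\Sigma\cap(\R\times B_0)=\R\times(\eta_\pm\cap B_0)$$
for some neighbourhood $B_0$ of $\La\cup O$.
\end{defn}

We first adapt Theorem \ref{approx} to arcs. For closed knots, a similar passage from smooth to totally real concordances is made in \cite{DRG1}.

\begin{Prop}\label{arcs}
Suppose that there is a smooth concordance of arcs $\Sigma$ from $\eta_-$ to $\eta_+$. Then there is a neighbourhood $B$ of $\La\cup O$ with the following property. Arbitrarily $C^0$--small smooth isotopies of $Y$, stationary on $B$, take $\eta_\pm$ to surgery arcs $\eta'_\pm$ for which there is a Lagrangian concordance of arcs from $\eta'_-$ to $\eta'_+$.
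\end{Prop}

\begin{proof}
We begin by closing up the arcs. After shrinking $B_0$, choose tubular neighbourhoods $B'\Subset B\Subset B_0$ of $\La\cup O$, each meeting the arcs in two short end segments. Remove $B'$ from $Y$ and attach a thin $1$--handle at the two points where the arcs leave $B'$. Near these points $\alpha=dz-y\,dx$ in coordinates in which the arcs follow the $x$--axis. So the handle, with its contact form, can be cut out of $J^1\R$ around the zero section.

Let $Y'$ be the interior of the result. The core of the handle completes $\eta_\pm$ to Legendrian knots $K_\pm\subset Y'$, and it completes $\Sigma$ to a smooth concordance $\Sigma'$. Over the handle and $B_0\setminus B'$, the surface $\Sigma'$ is the cylinder on one Legendrian arc. All the changes below avoid the handle and $B$, so they can be read in $Y$.

Next we make $\Sigma'$ totally real. Let $e$ be the Euler number of its normal bundle relative to the Reeb field at the ends. Let $c$ be the Chern number of $T(\R\times Y')|_{\Sigma'}$ relative to the frames $(\del_v,\dot K_\pm)$ at the ends. For null-homologous knots these are, up to sign, the differences of $tb$ and of $r$. After a generic perturbation $\Sigma'$ has finitely many complex points. Let $I_+$ and $I_-$ be the sums of the indices of the positive and of the negative ones. Since $\chi(\Sigma')=0$, Lai's formulas (see \cite{For}) read
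$$I_++I_-=e,\qquad I_+-I_-=c.$$
In particular $e\equiv c\pmod 2$.

Stabilise one of $K_\pm$ in a small ball away from $B_0$ and the handle, and extend $\Sigma'$ by the trace of the local smooth isotopy. This changes $e$ by $\pm1$, with opposite signs for the two ends. It changes $c$ by $\pm1$, with opposite signs for the two kinds of stabilisation. So finitely many such moves give $e=c=0$, and hence $I_+=I_-=0$.

Now $\Sigma'$ is Lagrangian outside a compact disc which misses the cylinder over the handle and $\overline B$. By the Eliashberg--Kharlamov cancellation theorem (see \cite{For}), the complex points can be removed in pairs by a $C^0$--small isotopy supported near arcs in this disc. The surface is then totally real. Apply Theorem \ref{approx}, keeping everything fixed over the handle and $B$, and return to $Y$.
\end{proof}

The next lemma is the version for graphs of the satellite construction in \cite[Theorem 2.4]{CNS}.

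\begin{Lem}\label{transport}
Let $C$ be a Lagrangian concordance of arcs from $\eta_-$ to $\eta_+$. There are a neighbourhood $\mathcal N$ of $\La\cup\eta_-\cup O$ and a contact embedding $\psi\colon\mathcal N\to Y$, equal to the identity near $\La\cup O$ and taking $\eta_-$ to $\eta_+$, such that
$$\La(\eta)\prec\La(\psi(\eta))\qquad\text{for every surgery arc }\eta\subset\mathcal N.$$
\end{Lem}

\begin{proof}
The Legendrian neighbourhood theorem gives an embedding $\psi$, equal to the identity near $\La\cup O$, with $\psi(\eta_-)=\eta_+$ and $\psi^*\alpha=\alpha$. Thus $\mathrm{id}\times\psi$ is symplectic. Since $C$ is a strip, there is a diffeomorphism $g\colon\R\times\eta_-\to C$ which is the identity for $v\ll0$ and over a neighbourhood of $\La\cup O$, and which equals $\mathrm{id}\times\psi$ for $v\gg0$.

Outside a compact rectangle, $g$ therefore comes with a symplectic extension to a neighbourhood. The relative Weinstein neighbourhood theorem extends it over the rectangle as well. There is no obstruction, because the Lagrangian complements of a Lagrangian plane form a contractible space.

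Together with the identity near $\R\times(\La\cup O)$, this gives a symplectic map $\Phi$ defined near $\R\times(\La\cup\eta_-\cup O)$ and injective on that set. It is the identity for $v\ll0$ and is $\mathrm{id}\times\psi$ for $v\gg0$. By compactness, $\Phi$ is an embedding on $\R\times\mathcal N$ when $\mathcal N$ is small. Place $\La(\eta)$ in $\mathcal N$. Then $\Phi(\R\times\La(\eta))$ is a Lagrangian concordance from $\La(\eta)$ to $\psi(\La(\eta))=\La(\psi(\eta))$.
\end{proof}

\subsection{Hyperbolic band sums}

Let $Y$ be as in Theorem \ref{A}. Exteriors are taken in the compact manifold $\overline Y$ with interior $Y$. The following is a gluing argument in the manner of \cite{Mye}.

\begin{Lem}\label{hyp}
Suppose that the graph $\La\cup\eta\cup O$ has excellent exterior $X$. Let $\La'$ be a band sum of $\La$ and $O$ along a band with core $\eta$, and let $\gamma$ be a small circle around the band. Then $Y\setminus(\La'\cup\gamma)$ is hyperbolic.
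\end{Lem}

\begin{proof}
A regular neighbourhood $H$ of the graph is a handlebody of genus two. We take $\gamma$ on $F=\del H$, as the boundary of the separating disc dual to $\eta$. Sliding $\La$ over $O$ shows that $H$ is a neighbourhood of $\La'$ with one $1$--handle attached. So the exterior $Z$ of $\La'$ in $H$ is a compression body. Let $F^\circ$ be $F$ minus an open annulus around $\gamma$; it consists of two punctured tori. The exterior $W$ of $\La'\cup\gamma$ is $X\cup_{F^\circ}Z$.

\emph{The surface $F^\circ$ is incompressible in $Z$.} Suppose that an essential curve in $F^\circ$ bounds a disc $D\subset Z$. If $\del D$ is nonseparating then, being null-homologous in $H$, it is a meridian of $\La$ or of $O$. Then $D\cdot\La'=\pm1$, which is absurd. Otherwise $\del D$ is parallel to $\gamma$, and $\La'$ lies on one side of $D$. This contradicts $[\La']=\pm[\La]\pm[O]$ in $H_1(H)$.

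Since $F^\circ$ is also incompressible in $X$, and $X$ and $Z$ are irreducible, $W$ is irreducible. Moreover $\pi_1(F)\subset\pi_1(X)$ injects into $\pi_1(W)$. The group of a Seifert fibred manifold with nonempty boundary contains no closed surface group of genus two, so $W$ is not Seifert fibred.

\emph{An incompressible annulus in $Z$ whose boundary curves lie on $F$ and are parallel to $\gamma$ is parallel into $F$.} Indeed, as $Z$ is a compression body, such an annulus is boundary compressible. The compressing disc meets $F$ in an arc joining the two boundary curves. Since $\gamma$ separates $F$, this arc lies in the annulus of $F$ between them. The claim follows from the irreducibility of $Z$.

Now let $T\subset W$ be an incompressible torus meeting $F^\circ$ minimally. If $T$ lies in $X$ or in $Z$, it is boundary parallel. Otherwise $T$ is a union of incompressible annuli lying alternately in $X$ and in $Z$. Each one in $X$ is parallel to an annulus of $F$, and by minimality that annulus contains $\gamma$. Hence all curves of $T\cap F^\circ$ are parallel to $\gamma$. By the last claim and minimality, each annulus in $Z$ is also parallel to an annulus of $F$ containing $\gamma$.

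On both sides of $F$ the annuli are therefore nested around $\gamma$. The two curves adjacent to $\gamma$ bound one annulus of $T$ in $X$ and one in $Z$. These two annuli make up $T$, which is thus parallel to the boundary of a neighbourhood of $\gamma$. So $W$ is atoroidal, and Thurston's theorem applies.
\end{proof}

\subsection{Proof of Theorem \ref{A}}

\begin{proof}
Choose a surgery arc $\eta_+$ which meets the Darboux chart exactly in the nonpositive $x$--axis. Apply Theorem \ref{myers} in the exterior of $\La\cup O$. We obtain an arc $\eta_-$ which agrees with $\eta_+$ near $\La\cup O$ and is smoothly concordant to it, and for which $\La\cup\eta_-\cup O$ has excellent exterior. After a smooth isotopy fixed near its ends, $\eta_-$ is Legendrian.

Let $B$ be given by Proposition \ref{arcs}. Choose $\delta\in(0,1)$ such that $B$ contains the segment $[-2\delta,0]$ of the $x$--axis. The rest of $\eta_+$ is at positive distance from $Q_\delta$. So if the isotopies in the proposition are small enough, the arc $\eta'_+$ is retractable. The graph $\La\cup\eta'_-\cup O$ still has excellent exterior.

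Apply Lemma \ref{transport} to the Lagrangian concordance from $\eta'_-$ to $\eta'_+$, obtaining $\psi\colon\mathcal N\to Y$. Choose a small ball in $\mathcal N$ around an interior point of $\eta'_-$, disjoint from $\La\cup O$, whose image under $\psi$ misses $Q_\delta$. Let $\eta_n$ be $\eta'_-$ stabilised $n$ times in this ball, and put $\La_n=\La(\eta_n)$. Each $\psi(\eta_n)$ is retractable. By \eqref{up}, Lemma \ref{transport} and Lemma \ref{finger}, in this order,
$$\La\prec\La_n\prec\La(\psi(\eta_n))\prec\La.$$

The knot $\La_n$ is obtained from $\La(\eta'_-)$ by $n$ full twists of the band. Its exterior is thus a Dehn filling of the exterior of $\La(\eta'_-)\cup\gamma$ along $\gamma$, and different $n$ give different slopes. By Lemma \ref{hyp} and Thurston's Dehn filling theorem, a subsequence of the $\La_n$ has hyperbolic and pairwise non-homeomorphic complements.
\end{proof}

\section{Concordance and isotopy in a fixed knot type}\label{fixed}

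In this section $\La$ is a fixed Legendrian knot in $S^3$. We construct a satellite operation all of whose values are concordant to $\La$ in both directions. We then show that, for suitable companions, the satellite remembers the rotation number of its companion up to sign. The use of uniform thickness to distinguish satellites is due to Etnyre and Honda \cite{EH2} and Etnyre and V\'ertesi \cite{EV}. Our pattern is not explicit, and Lemma \ref{thick} takes the place of a classification of Legendrian patterns.

\subsection{The satellite operation}

Embed a Darboux ball containing $\La$ into $J^1S^1$ and apply Theorem \ref{A} with $Y=J^1S^1$. We get a Legendrian knot $P\subset J^1S^1$ with hyperbolic complement and $\La\prec P\prec\La$. It is null-homologous, since it is homotopic to $\La$.

Let $V_0=S^1\times D^2\subset J^1S^1$ be a solid torus whose interior contains the ball and the projections of both concordances. Let $K\subset S^3$ be an oriented Legendrian knot. Rescaling $(y,z)$ and using the neighbourhood theorem gives a contact embedding of $V_0$ onto a solid torus $V_K$, concentric in a standard neighbourhood of $K$, which takes the zero section to $K$. Let $P(K)$ be the image of $P$. Its smooth type depends only on $tb(K)$ and the oriented smooth type of $K$.

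Any two coorientation preserving contact embeddings of a standard ball in $S^3$ are contact isotopic. So the image of $\La$ in $V_K$ is Legendrian isotopic to $\La$. Transporting the two concordances gives
\begin{equation}\label{sat}
\La\prec P(K)\prec\La\qquad\text{for every Legendrian knot }K\subset S^3.
\end{equation}
In particular $tb(P(K))=tb(\La)$.

\subsection{Solid tori containing the pattern}

Say that a solid torus $V\subset S^3$ \emph{carries} a knot $\La'$ \emph{with framing} $f$ if some orientation preserving diffeomorphism $(V_0,P)\to(V,\La')$ takes the product longitude to the longitude of slope $f$. For example, $V_K$ carries $P(K)$ with framing $tb(K)$.

Such a knot $\La'$ has a Seifert surface in $V$. If it is Legendrian, then $tb(\La')$ is therefore unchanged by any contact embedding of $V$ in $S^3$.

Let $k_f$ be the knot type carried with framing $f$ by an unknotted solid torus.

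\begin{Lem}\label{twist}
$TB(k_f)\to-\infty$ as $f\to+\infty$.
\end{Lem}

\begin{proof}
The exteriors of the $k_f$ are Dehn fillings of the hyperbolic exterior of $P$ along distinct slopes. Hence each knot type occurs only finitely often among the $k_f$, and $a(k_f)\to\infty$.

Choose a Legendrian representative in $J^1S^1$ of the mirror image of $P$. It is null-homologous; let $b$ be its Thurston--Bennequin number. For $f\geq1$, its satellite along a Legendrian unknot with $tb=-f$ has type $\bar k_f$ and has $tb=b$. So $TB(\bar k_f)\geq b$, and (F4) gives $TB(k_f)\leq-a(k_f)-b$.
\end{proof}

Fix an integer $f_0\geq0$ with $TB(k_f)<tb(\La)$ for all $f\geq f_0$, and put $m=f_0+2$.

\begin{Lem}\label{thick}
Suppose that an unknotted solid torus $V$ carries, with framing $-1$, a Legendrian knot $\La'$ with $tb(\La')=tb(\La)$. Then $V$ has a Legendrian core with $tb\geq-1-m$.
\end{Lem}

\begin{proof}
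Shrink $V$ slightly so that its boundary is convex, with dividing slope $s<0$. Let $n\leq0$ be the integer with $n-1\leq s<n$. By (F2), $V$ has a Legendrian core with $tb=n-2$. It remains to show that $n\geq-1-f_0$, and we may assume that $n<0$.

By (F2), $V$ lies in a concentric $N(L)$ with $tb(L)=n$. Unknotting $N(L)$ adds $-1-n$ to the framing. It therefore takes $\La'$ to a Legendrian knot of type $k_{-2-n}$ whose Thurston--Bennequin number is $tb(\La)$. By the choice of $f_0$ we have $-2-n<f_0$, as required.
\end{proof}

The number $m$ depends only on $P$, so we are free to choose the companions after it. Given $N$, put
$$d=m+1,\qquad q=2d+1,\qquad p=Nq+d.$$
Then $p>q>1$ are coprime. By (F3), the rotation numbers of the representatives of $T_{-p,q}$ with $tb=-pq$ are
$$jq\pm d,\qquad j=1-N,\ 3-N,\ \dots,\ N-1.$$
Consecutive numbers in this list differ by $2d$ or $2d+2$. So any two differ by more than $2m$, and exactly $N$ of them are positive.

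\begin{Lem}\label{rho}
Let $V$ be a solid torus with oriented core of type $T_{-p,q}$. Suppose that $V$ carries, with framing $-pq$, a Legendrian knot $\La'$ with $tb(\La')=tb(\La)$. Let $N(K)$ be a concentric standard neighbourhood containing $V$ in its interior, with $tb(K)=-pq$ and $K$ oriented like the core. Then $\rho(V):=r(K)$ does not depend on the choice of $N(K)$. It is unchanged when $V$ is moved by a smooth isotopy of $S^3$ fixing $\La'$.
\end{Lem}

\begin{proof}
Such an $N(K)$ exists by (F3). Unknotting $N(K)$ adds $pq-1$ to all longitudinal slopes, and it takes $V$ to a solid torus satisfying the hypotheses of Lemma \ref{thick}. Hence $V$ has a Legendrian core $L$ with $tb(L)\geq-pq-m$.

Let $N(K')$ be any neighbourhood as in the statement. Unknotting $N(K')$ takes $L$ to a Legendrian unknot with
$$tb=tb(L)+pq-1\geq-1-m,\qquad |r|=|r(L)-r(K')|.$$
The second equality holds because the difference between the rotation numbers of two cores can be computed in any trivialisation of $\xi$ over $N(K')$. Bennequin's inequality $tb+|r|\leq-1$ gives $|r(L)-r(K')|\leq m$. The same holds for $K$. Thus $|r(K)-r(K')|\leq2m$, and our choice of $p$ and $q$ forces $r(K)=r(K')$.

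Finally, let $V_t$ be the image of $V$ under an isotopy fixing $\La'$. Every $V_t$ satisfies the hypotheses of the lemma. A neighbourhood $N(K)$ which serves for $V_t$ also serves for $V_{t'}$ when $t'$ is close to $t$. So $\rho(V_t)$ is locally constant, hence constant.
\end{proof}

\subsection{Proof of Theorem \ref{B}}

\begin{proof}
Let $K_1,\dots,K_N$ be representatives of $T_{-p,q}$ with $tb=-pq$ and with distinct positive rotation numbers. Put $\La_i=P(K_i)$. These knots are smoothly isotopic, and $\La\prec\La_i\prec\La$ by \eqref{sat}.

Suppose that $\La_i$ and $\La_j$ are Legendrian isotopic. Then the time-one map $\varphi$ of some contact isotopy takes $\La_i$ to $\La_j$. Both $\varphi(V_{K_i})$ and $V_{K_j}$ carry $\La_j$ with framing $-pq$, and
$$\rho(\varphi(V_{K_i}))=r(K_i),\qquad\rho(V_{K_j})=r(K_j).$$

The incompressible torus $\del V_{K_j}$ cuts the exterior of $\La_j$ into a hyperbolic piece and a torus knot exterior. It is therefore the only torus of the JSJ decomposition. The same is true of $\del\varphi(V_{K_i})$. By the uniqueness of that decomposition, an isotopy of $S^3$ fixing $\La_j$ takes one torus to the other. It takes $\varphi(V_{K_i})$ to $V_{K_j}$, since these are the sides containing $\La_j$, although it may reverse the orientation of the core.

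Lemma \ref{rho} now gives $r(K_i)=\pm r(K_j)$. Both numbers are positive, so $i=j$.
\end{proof}

\section{Applications and Remarks}\label{app}

\subsection{Hypersurfaces of contact type}

\begin{proof}[Proof of Theorem \ref{C}]
Let $W\cong S^1\times D^3$ be the standard ball with one Weinstein $1$--handle attached, and let $Y=\del W\cong S^1\times S^2$. Let $\La\subset Y$ be a Legendrian knot smoothly isotopic to $S^1\times\{pt\}$. Theorem \ref{A} gives a knot $\La'\prec\La$ with hyperbolic complement. Writing $S^j$ for $j$ positive stabilisations, we have $S^j\La'\prec S^j\La$.

Let $W_j$ and $W'_j$ be obtained from $W$ by attaching a Weinstein $2$--handle along $S^j\La$ and $S^j\La'$ respectively. The two handles of $W_j$ cancel smoothly, so $\del W_j\cong S^3$. Its contact structure is fillable, hence standard \cite{Eli}. By the theorem of Gromov and McDuff \cite{Gro,McD}, the completion of $W_j$ is symplectomorphic to the standard $\R^4$.

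The negative Liouville flow embeds $(-\infty,0]\times Y$ in $W$. Translate the concordance from $S^j\La'$ to $S^j\La$ so that it is cylindrical outside a compact subset of $(-T,0)\times Y$, for some large $T$. Its part in $[-T,0]\times Y$, together with the core of the $2$--handle, is a smooth Lagrangian disc in $W_j$. This disc is attached along $S^j\La'$ to the domain $W\setminus((-T,0]\times Y)$, which is a rescaled copy of $W$. It is tangent to the Liouville field near its boundary.

By the Weinstein neighbourhood theorem, the disc is the core of a thin Weinstein handle attached to that domain. Hence $W'_j$, rescaled and with a thin handle, embeds symplectically in $\R^4$. Its boundary is a hypersurface of contact type.

The domain $W'_j$ is contractible because $\La'$ generates $\pi_1(W)$. So $\del W'_j$ is an integral homology sphere. These boundaries are Dehn fillings of the exterior of $\La'$ along distinct slopes. By Thurston's theorem they include infinitely many distinct hyperbolic manifolds.
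\end{proof}

\subsection{Concluding Remarks}

In $S^3$, the concordance from $\La$ to $\La_n$ in Theorem \ref{A} is decomposable, with one minimum and one saddle. Agol \cite{Ago} proved that ribbon concordance is a partial order. So when $\La_n$ and $\La$ have different smooth types, no concordance from $\La_n$ to $\La$ is ribbon. As explained in \cite{DRG2}, none is decomposable or regular either. Thus every Legendrian knot in $S^3$, including $U$, is the positive end of a non-regular Lagrangian concordance. Other non-decomposable cobordisms appear in \cite{Cas,Gol2,Gua}.

Our knots are not explicit, since we have no bound on the number of stabilisations needed in Theorem \ref{approx}. Two further questions are not settled here. The first is whether $\La\prec U$ implies $U\prec\La$. The second is whether a Lagrangian concordance which is smoothly isotopic to the trace of an isotopy must have Legendrian isotopic ends. The concordances from $\La_i$ to $\La_j$ given by Theorem \ref{B} pass through $\La$, and we make no claim that they are smoothly trivial.

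\end{document}
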